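\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Density profile and finite-size current in a two-dimensional driven lattice gas with open boundaries: proof of the $(\ln z)^{2/3}/z$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady state of the two-dimensional asymmetric exclusion process between two particle reservoirs. Throughout the maximal current phase we prove that the excess density at distance $z$ from a source of strength $\delta$ lies between two constant multiples of $\min\{\delta,z^{-1}(\ln z)^{2/3}\}$. This establishes, up to constants, the profile that Janssen and Oerding predicted by field theoretic methods. If the second reservoir has the bulk density and is placed at distance $L$, the current exceeds its bulk value by an amount of exact order $L^{-2}(\ln L)^{4/3}$. The proof combines a nonperturbative renormalization of the diffusion constant with an entropy balance across a random surface.
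\end{abstract}

\maketitle

\section{Introduction}

In a system that carries a steady current of a conserved quantity, a wall can be felt deep inside the sample without any tuning of parameters. The simplest example is a lattice gas with hard core repulsion, driven from one reservoir to another. Krug~\cite{Krug} found that the bulk selects the density of maximal current whenever this density lies between those of the source and the sink. The profile then relaxes by a power law. In one dimension the exact solutions~\cite{SD,DEHP} give the decay $z^{-1/2}$, and its universality was examined in Ref.~\cite{HKPS}.

Two is the upper critical dimension of driven diffusion, where the longitudinal diffusivity grows like $(\ln t)^{2/3}$~\cite{vBKS,JS}. Janssen and Oerding~\cite{JO} extended the field theory to a half space. From the perturbative renormalization group they obtained, for $d=2$,
\begin{equation}
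\Phi(z)\simeq\Phi_0\bigl[1+{\rm const}\cdot\Phi_0\,z\,(\ln z)^{-2/3}\bigr]^{-1},\label{JO}
\end{equation}
where $\Phi$ is the excess density and $\Phi_0$ its boundary value. They listed the case of two reservoirs at a finite distance as an open problem.

The bulk behavior has since been put on a rigorous basis. After the lower bound of Ref.~\cite{LQSY}, Yau~\cite{Yau} proved the exponent $2/3$ for the exclusion process up to subleading factors, and simulations confirmed it~\cite{KNSS}. The sharp asymptotics and a Gaussian scaling limit were obtained by Cannizzaro, Moulard, and Toninelli~\cite{CMT} for the stochastic Burgers equation, and by Moulard~\cite{Moulard} for the exclusion process. These theorems concern homogeneous states with an explicit invariant measure. With open boundaries the invariant measure is unknown. There the bulk density has been determined in any dimension~\cite{Bah}, and a viscous Burgers equation has been derived for weak reservoirs in $d\ge3$~\cite{BEMM}. A recent numerical study of the open planar model~\cite{LLZT} leaves the boundary scaling undetermined. We know of no earlier proof of Eq.~(\ref{JO}), even up to constants.

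In this paper we give such a proof for the exclusion process, with fixed asymmetry and reservoirs of arbitrary strength. We also find the order of the finite-size correction to the current. Two difficulties have to be overcome. The enhanced diffusivity must be shown to act in an unknown inhomogeneous state. In addition, the entropy produced near the source is of order one, whereas only an amount of order $z^{-3}(\ln z)^2$ is produced beyond distance $z$, and this small part must be isolated.

Several tools are borrowed. Local entropy balances go back to Holley and Stroock~\cite{HS}, and block estimates to Ref.~\cite{GPV}. Decompositions of currents modulo the range of the generator come from the nongradient method~\cite{LY}, and the use of flows follows Ref.~\cite{JM}. The idea that upper and lower bounds on the diffusivity improve each other is that of Refs.~\cite{LQSY,Yau}. We do not use the theorems on the bulk diffusivity, because we need a local version, which is proved here.

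In Sect.~\ref{model} we define the model and state the result. Sect.~\ref{eom} contains the entropy balance and its elementary consequences. In Sect.~\ref{rg} we renormalize the diffusion constant, estimate the entropy flux through a surface, and iterate over length scales. Sect.~\ref{sum} is a summary. Two steps of the proof are carried out in Appendices~\ref{A} and~\ref{B}.

\section{The Model}\label{model}

The sites $x=(x_1,x_2)$ form a cylinder with columns $1\le x_1\le L$ and rows $x_2\in\mathbb Z/N\mathbb Z$, where $N\ge L$. We put $s_x=1$ for a particle and $s_x=-1$ for a hole. A particle jumps from $x$ to an empty site $x+e_1$ at rate $1$. The spins at $x$ and $x+e_2$ are exchanged at rate $1/2$. An empty site of the first column is filled at rate $(1+\delta)/2$, and a particle in the last column is removed at rate $(1+\delta')/2$. The reservoir densities are thus $(1+\delta)/2$ and $(1-\delta')/2$. We take $\delta,\delta'\in[0,1]$, which is the maximal current phase together with its boundary.

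Let $\cL$ be the generator, $\nu$ the unique steady state, and $\E$ the expectation in $\nu$. We write $\Phi(z)=\E s_x$ for $x_1=z$, $j$ for the current per row, and $\Delta=4j-1$. Our result is the following.

{\em There are absolute constants $c,C>0$ such that for $0<\delta\le1$, $0\le\delta'\le1$, $N\ge L\ge L_0(\delta)$, and $2\le z\le cL$,
\begin{equation}
c\min\Bigl\{\delta,\frac{(\ln z)^{2/3}}z\Bigr\}\le\Phi(z)\le C\min\Bigl\{\delta,\frac{(\ln z)^{2/3}}z\Bigr\}.\label{main}
\end{equation}
If $\delta'=0$, then also
\begin{equation}
c\,\frac{(\ln L)^{4/3}}{L^2}\le j-\frac14\le C\,\frac{(\ln L)^{4/3}}{L^2}.\label{mainj}
\end{equation}
The lower bound in (\ref{mainj}) holds for every $\delta'$.}

Since the constants do not depend on $\delta$, Eq.~(\ref{main}) contains the whole crossover described by (\ref{JO}). It passes to every limit of $\nu$ on the half plane.

We use the standard monotonicity of the exclusion process under the basic coupling~\cite{Lig}: $\nu$ is stochastically increasing in $\delta$ and decreasing in $\delta'$. If the two reservoir densities coincide, the steady state is a product measure. Denoting by $\mu_u$ the product measure with mean spin $u$, we therefore have
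\begin{equation}
\mu_{-\delta'}\le\nu\le\mu_\delta .\label{dom}
\end{equation}
The reflection $(x_1,s)\to(L+1-x_1,-s)$ interchanges $\delta$ and $\delta'$.

Below, $\lesssim$ means an inequality up to an absolute constant, $\asymp$ means two such inequalities, and $u_\pm=\max(\pm u,0)$. The letters $C$ and $\kappa$ denote large and small absolute constants, which may change from line to line.

\section{Equations of motion and elementary bounds}\label{eom}

\subsection{Entropy balance}

Put $\nabla_is_x=s_x-s_{x-e_i}$ and $w_x=s_xs_{x-e_1}$. Particle conservation gives
\begin{equation}
1+\Delta=(1+\delta)(1-\Phi(1))=(1+\delta')(1+\Phi(L))=1-\E\nabla_1s_x-\E w_x.\label{cur}
\end{equation}
By monotonicity, $\Delta$ increases with both $\delta$ and $\delta'$. In particular $\Delta\ge0$.

Let $\nu_A$ be the marginal of $\nu$ on a set $A$ of sites, and let $s^{xy}$ be the configuration with the spins at $x,y\in A$ exchanged. The Hellinger distance $h_A$, defined by
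\[
h_A(x,y)^2=\sum_s\bigl(\sqrt{\nu_A(s)}-\sqrt{\nu_A(s^{xy})}\bigr)^2,
\]
increases with $A$. We measure the dissipation beyond column $z$ by
\[
I(z)=N^{-1}\sum_{\text{bonds }xy\subset A}h_A(x,y)^2,\qquad A=\{x_1\ge z\}.
\]
This is a nonincreasing function of $z$.

Now let $A$ consist of a nonempty final segment of every row. We evaluate the identity $\E\,\cL\ln\nu_A=0$ move by move. By $\ln u\le2(\sqrt u-1)$, a transverse bond inside $A$ contributes at most $-h_A^2/2$. A longitudinal bond from $x$ to $y$ contributes at most $-h_A^2/2+\E(s_y-s_x)/2$. The last terms telescope along each row.

The removal of particles contributes $-\frac12(1+\delta')\E[(1+b)\artanh b]$ per row, where $b$ is the conditional mean of the last spin given the rest of $A$. The function $(1-u)\artanh u$ is concave. By Jensen's inequality and (\ref{cur}), this term and the telescoped term $\Phi(L)/2$ add up to at most
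\[
\tfrac12\bigl[(1+\Delta)\artanh u-u\bigr],\qquad u=-\Phi(L)=\frac{\delta'-\Delta}{1+\delta'}.
\]
This is $\lesssim{\cal E}(\delta')$, where ${\cal E}(\delta')=\delta'^3+\delta'\Delta$. If $A$ is the whole cylinder, the source is treated in the same way, and
\begin{equation}
I(1)\lesssim{\cal E}(\delta)+{\cal E}(\delta')\lesssim1.\label{glob}
\end{equation}

Suppose instead that $A$ avoids the first column. Consider a cut bond, with $x\in A$ and $y\notin A$. Given the spins in $A\setminus\{x\}$, let $a$ and $b$ be the conditional means of $s_y$ and $s_x$. Let $p$ be the conditional probability of $(s_y,s_x)=(1,-1)$ and $p'$ that of $(-1,1)$. Filling $x$ changes $\ln\nu_A$ by $2\artanh b$.

A longitudinal cut bond, together with the telescoped term $-\E s_x/2$, contributes $\E[2p\artanh b-b/2]$. We have $2p\le1-b$ and $(1-b)(\artanh b-b)\le b^3/3$ for $b\ge0$, while $\artanh b\le b$ for $b\le0$. The contribution is therefore at most $\E f$, where
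\begin{equation}
f=\tfrac12(a-b)b-\tfrac12w_xb+\tfrac13b_+^3 .\label{f}
\end{equation}
A transverse cut bond contributes
\begin{equation}
\tfrac12\E[(a-b)\artanh b]\lesssim h_{A\cup\{y\}}(x,y)\,(\E b^2)^{1/2}.\label{ft}
\end{equation}
Indeed, for $b\ge0$ only $a>b$ matters, and then $a-b=2(p-p')\le4\sqrt p(\sqrt p-\sqrt{p'})$ and $\artanh b\le b/\sqrt{1-b}$. The case $b<0$ is symmetric. Both (\ref{f}) and (\ref{ft}) are bounded by constants. Altogether
\begin{equation}
\tfrac12\sum_{\text{bonds in }A}h_A^2\le\sum_{\text{cut bonds}}(\text{contribution})+CN{\cal E}(\delta').\label{bal}
\end{equation}

\subsection{Block averages and conditional densities}

Fix integers $z_0\ge1$ and $Z$, with $Z$ large and $z_0+12Z\le L$. Choose $\theta$ such that $\ell=1/\theta$ is a power of two and
\begin{equation}
I(z_0)\le Z\theta^4,\qquad 100/Z\le\theta\lesssim Z^{-1/4}.\label{theta}
\end{equation}
By (\ref{glob}) one may always take $\theta^4\asymp I(z_0)/Z+Z^{-4}$. We write
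\[
\gamma=(\ln Z)^{1/3},\qquad S_k=\{x:\ z_0+kZ\le x_1\le z_0+(12-k)Z\}.
\]
A field is a family $F=(F_x)$ of functions of the spins in the columns $\ge z_0$. Its translate $(F_{x+y})$ is written $F_{\cdot+y}$. We put
\[
\langle F\rangle=(NZ)^{-1}\sum_x\E F_x,\qquad\|F\|=\langle F^2\rangle^{1/2}.
\]
In this subsection the sums run over $S_1$. Later they run over the support of a weight, which lies in $S_3$ up to translations. All translations below are by less than $20\ell\le Z/5$.

If $F$ is invariant under the exchange of $s_x$ and $s_y$, the Cauchy--Schwarz inequality gives $|\E F(s_x-s_y)|\le2h(x,y)(\E F^2)^{1/2}$. Here $h$ refers to the columns $\ge z_0$. A transposition is a product of neighbor transpositions along a path, each used at most twice. Hence $h(x,y)$ is at most twice the sum of $h$ along the path. Summing over translates, we obtain
\begin{equation}
|\langle F\,(s_{\cdot+y}-s_{\cdot+y'})\rangle|\lesssim|y-y'|\,\theta^2\|F\|\label{ex}
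\end{equation}
whenever $F_x$ is invariant under the exchange of $x+y$ and $x+y'$.

Let $m_x$ be the mean spin in the square $x+[6\ell,7\ell)^2$. Let $m'_x$ be the mean in a disjoint square of the same size, at distance $O(\ell)$. Pair the sites of the two squares and apply (\ref{ex}) to each pair, with $F$ equal to $m-m'$ less the term of that pair. This gives $\|m-m'\|^2\lesssim\theta\|m-m'\|+\theta^2$, that is,
\begin{equation}
\|m-m'\|\lesssim\theta.\label{two}
\end{equation}
By (\ref{cur}), (\ref{ex}), and $\Delta\ge0$ we have $\langle w\rangle\le C\theta^2$. Moving the two spins of $w$ into the two squares changes $\langle w\rangle$ by $O(\theta)$. Thus $\langle mm'\rangle\le C\theta$, and (\ref{two}) gives $\|m\|\lesssim\theta^{1/2}$.

Put $n=\lceil5\ln Z\rceil+1$. Let ${\cal G}_x$ be generated by all spins other than $s_x$ in the columns $\ge x_1-n$, and let
\[
B_x=\E[s_x|{\cal G}_x].
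\]
Let $m^{(r)}_x$ be the mean spin in an $r\times r$ square just to the left of these columns, with $n\le r\le\ell$. Apply (\ref{ex}) to $F=\E[s-m^{(r)}|{\cal G}]$. The result is
\begin{equation}
\|B-\E[m^{(r)}|{\cal G}]\|\lesssim r\theta^2.\label{Br}
\end{equation}
For $|y|_\infty\le4\ell$ the mean $m_x$ is ${\cal G}_{x+y}$-measurable. Taking $r=\ell$ and using (\ref{two}), we find
\begin{equation}
\|B_{\cdot+y}-m\|\lesssim\theta\quad(|y|_\infty\le4\ell),\qquad\|B\|\lesssim\theta^{1/2}.\label{Bm}
\end{equation}

The negative part of $B$ obeys a stronger bound. By (\ref{dom}), $\E(m^{(r)}+\delta')_-^8\lesssim r^{-8}$. Together with (\ref{Br}) this yields
\[
\langle{\bf 1}\{B_->\delta'+t\theta\}\rangle\lesssim(rt\theta)^{-8}+r^2\theta^2t^{-2}.
\]
For $1\le t\le\ell$ choose $r=\lceil\ell t^{-3/5}\rceil$. Both terms are then $O(t^{-16/5})$, so that
\begin{equation}
\langle B_-^3\rangle\lesssim\theta^3+\delta'^3.\label{neg}
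\end{equation}

Finally, order the sites by columns from right to left, and arbitrarily within a column. Split each spin into a martingale difference and its conditional mean given the earlier spins. The latter is a conditional mean of $B$. Therefore, if $F_{x,y}$ depends only on columns to the right of $x+y$,
\begin{equation}
\Bigl\|\sum_yF_{\cdot,y}\,s_{\cdot+y}\Bigr\|\le\Bigl(\sum_y\|F_{\cdot,y}\|^2\Bigr)^{1/2}+\sum_y\|F_{\cdot,y}B_{\cdot+y}\|.\label{mart}
\end{equation}

\section{Renormalization group analysis}\label{rg}

\subsection{Bulk renormalization}

The bound (\ref{ex}) involves the bare diffusion constant. To improve it we use stationarity once more, through algebraic identities on the infinite lattice.

For a polynomial $V=\sum_AV_A\prod_{x\in A}s_x$, let $|V|_1$ and $|V|_2$ be the $\ell^1$ and $\ell^2$ norms of its coefficients. We say that $V$ has {\em size} $R$ if $|V|_1\le R$ and $V$ depends only on sites with $|x|_\infty\le R$. We call $V$ {\em neutral} if its coefficients of each degree sum to zero. Let $\tau_y$ denote translation, and write $\nabla_is$ and $w$ for $\nabla_is_0$ and $w_0$. A {\em representation} of $V$ of size $R$ is an identity
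\begin{equation}
V=P_1\nabla_1s+P_2\nabla_2s+\cL u+\sum_{i=1}^2(\tau_{e_i}-1)v_i ,\label{rep}
\end{equation}
in which $u,v_1,v_2$ are neutral, $P_i$ does not involve $s_0$ or $s_{-e_i}$, and all five polynomials have size $R$. Its {\em cost} is $|P_1|_2+|P_2|_2$.

Coarse graining is done with rectangles. For powers of two $p,q$, let $m^{p,q}$ be the mean spin in $(-2p,-p]\times(-2q,-q]$. Summation by parts along rows gives
\[
m^{p,q}-m^{2p,q}=\sum_yG(y)\,\tau_y\nabla_1s .
\]
The kernel $G$ is supported in $(-4p,-p]\times(-2q,-q]$. It is $1/q$ times a function of $y_1$ that is bounded by $1$ and has slope at most $1/p$. Hence
\begin{equation}
|G|_2^2\lesssim\frac pq,\quad|G|_1\lesssim p,\quad|\nabla G|_2^2\lesssim\frac{p/q}{\min(p,q)},\quad|\nabla G|_1\lesssim1+\frac pq .\label{flow}
\end{equation}
Doubling $q$ is the same with the directions interchanged. Along a sequence of doublings, the kernels of a given direction have supports of bounded overlap. Their squared $\ell^2$ norms therefore add, up to a constant.

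In Appendix~\ref{A} we prove the following two statements by induction on the scale.

(R1) {\em There is an absolute constant $M$ such that, for every $R\ge2$, $\nabla_1s$ has a representation of size $R$ and cost at most $M(\ln R)^{-1/3}$.}

(R2) {\em For every large power of two $q$ there is $p\asymp q(\ln q)^{1/3}$ such that $w-s_0m^{p,q}$ has a representation of size $q^C$ and cost $\lesssim(\ln q)^{1/3}$.}

They express the two halves of the statement that the effective diffusion constant at scale $R$ is of order $(\ln R)^{2/3}$.

To use them in the steady state, let $V$ have a representation of size $R\le\ell$ and cost $\Gamma$. Let $\Psi$ be a field supported in $S_3$, with $\Psi_x$ depending only on the columns in $(x_1+R+2,\,x_1+7\ell]$. Writing $V_x=\tau_xV$, we claim that
\begin{equation}
|\langle\Psi V\rangle|\lesssim\theta^2\bigl(\Gamma\|\Psi\|+R^C[\Psi]\bigr),\qquad
[\Psi]=\|\cL\Psi\|+\sum_i\|\Psi_{\cdot+e_i}-\Psi\|+\theta^{1/4}\|\Psi\|_\infty .\label{tr}
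\end{equation}

By (\ref{ex}), the first two terms of (\ref{rep}) contribute $O(\theta^2\|\Psi P_i\|)$. The constant term of $P_i^2$ is $|P_i|_2^2$. In any other monomial of $\Psi^2P_i^2$ we may replace a leftmost spin by $B$. Thus (\ref{Bm}) gives
\[
\|\Psi P_i\|^2\le|P_i|_2^2\|\Psi\|^2+CR^2\theta^{1/2}\|\Psi\|_\infty^2 .
\]
By stationarity, $\langle\Psi\cL u\rangle=-\langle u\cL\Psi\rangle$. In the last term of (\ref{rep}) we sum by parts. What remains is a neutral polynomial multiplied by $\cL\Psi$ or by a difference of $\Psi$. Two monomials of equal degree are connected by at most $R^C$ neighbor exchanges. Hence a neutral polynomial of size $R$ has the form
\begin{equation}
\sum_{i,y}Q_{i,y}\,\tau_y\nabla_is,\qquad\sum_{i,y}|Q_{i,y}|_1\le R^C,\label{neut}
\end{equation}
where $Q_{i,y}$ does not involve $s_y$ or $s_{y-e_i}$. Another application of (\ref{ex}) proves (\ref{tr}).

As a first consequence, take $V=\nabla_1s$ and $R=\ell^\kappa$, and let $\Psi$ be the indicator of $z<x_1\le z'$. Then $[\Psi]\lesssim\theta^{1/4}$, and (R1) gives
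\begin{equation}
|\Phi(z')-\Phi(z)|\lesssim Z\theta^2/\gamma\qquad\text{for columns $z,z'$ of $S_3$.}\label{osc}
\end{equation}

\subsection{Current and density}

We next replace $w$ by the square of the coarse grained density. Let $\Omega$ be a field supported in $S_3$ such that $\Omega_x$ is a function of $x$ and $m_x$. Assume that for some $\omega>0$ and all $|y|_\infty\le4\ell$,
\begin{equation}
\|\Omega\|\lesssim\omega,\quad\|\Omega\|_\infty\lesssim\gamma\omega,\quad\|\cL\Omega\|\lesssim\theta^{1/2}\omega,\quad\|\Omega_{\cdot+y}-\Omega\|\lesssim\omega\,(|y|/\ell)^{1/2}.\label{hyp}
\end{equation}
In Appendix~\ref{B} we deduce from (R1), (R2), and (\ref{tr}) that
\begin{equation}
|\langle\Omega\,(w-m^2)\rangle|\lesssim\gamma\omega\theta^2+\theta\|\Omega m\|.\label{const}
\end{equation}

Let $\Omega$ be the piecewise linear function of $x_1$ that equals $1$ on $S_4$ and vanishes outside $S_3$. Then (\ref{hyp}) holds with $\omega=1$. Equations (\ref{cur}), (\ref{ex}), and (\ref{const}) give
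\[
\Delta+\langle\Omega m^2\rangle\lesssim\gamma\theta^2+\theta\langle\Omega m^2\rangle^{1/2}.
\]
Since $\Delta\ge0$, we conclude with (\ref{Bm}) that
\begin{equation}
\Delta\lesssim\gamma\theta^2,\qquad\|m\|+\|B\|\lesssim\gamma^{1/2}\theta\quad\text{on }S_4.\label{dens}
\end{equation}

\subsection{Surface terms}

We now show that the dissipation beyond the strip is bounded by a sublinear function of the dissipation within it:
\begin{equation}
I(z_0+7Z)\lesssim\gamma^{3/2}\theta^3+{\cal E}(\delta').\label{surf}
\end{equation}
A flat cut in (\ref{bal}) is inconvenient, because the conditional means $b$ along it are not adapted to a common filtration. We use a random cut.

Let the offsets $\xi_k$, one for each row, be independent exponential variables of mean one, independent of the spins. Give the site $x$ the label $\lambda_x=x_1-\xi_{x_2}$, and put
\[
A_t=\{x:\ \lambda_x\ge t\ \text{ or }\ x_1\ge z_0+7Z\}.
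\]
Let $\varphi$ be the tent function of height one on $[z_0+5Z,z_0+6Z]$. We apply (\ref{bal}) to $A_t$, average over the offsets, and integrate against $\varphi(t)\,dt/(NZ)$. The left side is at least $I(z_0+7Z)/4$. In this subsection $\langle\cdot\rangle$ and $\|\cdot\|$ include the average over the offsets.

A transverse bond in column $x_1$ is cut only if $x_1\ge t$, and then with probability at most $2e^{-(x_1-t)}$. Columns with $x_1-t>5\ln Z$ contribute $O(Z^{-5})$. In the other columns $b$ is a conditional mean of $B$. By (\ref{ft}) and (\ref{dens}), the transverse bonds contribute $O(\gamma^{1/2}\theta^3)$.

Longitudinal cuts in column $z_0+7Z$ have probability $O(e^{-Z})$. A site $x$ to the left of that column is the first site of $A_t$ in its row if $t\le\lambda_x<t+1$. On this event the set $A_t\setminus\{x\}$ does not depend on $\xi_{x_2}$. The probability of the event is
\[
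g(x_1-t)\,e^{-(x_1-t)},\qquad g(u)=\min(e^u,e)-1\quad(u\ge0),
\]
and $e^{-(x_1-t)}$ is the density of $\lambda_x$ at $t$. We may therefore put $t=\lambda_x$, at the price of the bounded factor $g(\xi_{x_2})$, whose mean is one.

Call $x$ good if all offsets of rows within distance $7\ell$ of $x$ are at most $5\ln Z$. The other sites contribute $O(\ell Z^{-5})$. With
\[
W_x=\varphi(\lambda_x)\,g(\xi_{x_2})\,{\bf 1}\{x\text{ good}\}
\]
we arrive at
\begin{equation}
\tfrac14I(z_0+7Z)\le\langle Wf\rangle+C\gamma^{1/2}\theta^3+C{\cal E}(\delta').\label{Wf}
\end{equation}
In $f_x$, the means $a_x$ and $b_x$ are now conditioned on the $\sigma$-algebra ${\cal F}_x$ generated by $A_{\lambda_x}\setminus\{x\}$. These $\sigma$-algebras are nested. For fixed offsets, the variables $s_x-b_x$ are thus martingale differences.

For good $x$ we have ${\cal F}_x\subset{\cal G}_x$, and $m_x$ is ${\cal F}_x$-measurable. Jensen's inequality transfers (\ref{Bm}), (\ref{neg}), and (\ref{dens}) to $b$:
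\begin{equation}
\langle W(b-m)^2\rangle\lesssim\theta^2,\qquad\langle Wb^2\rangle\lesssim\gamma\theta^2,\qquad\langle Wb_-^3\rangle\lesssim\theta^3+\delta'^3.\label{bb}
\end{equation}

Fix a smooth odd function $\chi$ with $\chi(u)=u$ for $|u|\le1$, $0\le\chi'\le1$, $|\chi|\le2$, and $\chi''$ bounded. Put
\[
\theta_0=\gamma^{3/2}\theta,\qquad\psi_x=\theta_0\,\chi(m_x/\theta_0),\qquad X=\langle W|b|^3\rangle .
\]
We shall use the pointwise bounds
\[
|\psi|m^2\lesssim|b|^3+\theta_0(b-m)^2,\qquad(b-\psi)^2\lesssim(b-m)^2+|b|^3/\theta_0 .
\]
For the first, distinguish $|m|\le2|b|$ from $|m|>2|b|$. For the second, compare both $b$ and $\psi$ with $\theta_0\chi(b/\theta_0)$. With the abbreviation $\varrho=\theta_0\theta^2+\theta(\theta_0X)^{1/2}$, these bounds give
\begin{equation}
\theta\langle W\psi^2m^2\rangle^{1/2}+\gamma^{3/2}\theta^2\|W(b-\psi)\|\lesssim\varrho.\label{rho}
\end{equation}

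The main term of (\ref{f}) is split as
\begin{equation}
\langle Wwb\rangle=\langle W\psi w\rangle+\langle U\,s_{\cdot-e_1}\rangle+\langle W(b-\psi)ab\rangle,\qquad U=W(b-\psi)(s-b).\label{split}
\end{equation}
We treat the three terms in turn.

In the first term the offsets can be averaged out. This replaces $W$ by a function $\bar\varphi(x_1)\le1$ that is supported in $S_5$ and has slope $O(1/Z)$. The field $\Omega=\bar\varphi\psi$ satisfies (\ref{hyp}) with $\omega=\gamma^{1/2}\theta$. Indeed, $\cL m$ is $\ell^{-2}$ times a sum of $O(\ell)$ monomials, and $m_{\cdot+y}-m$ is $\ell^{-2}$ times a signed sum of $O(\ell|y|)$ spins. Hence (\ref{mart}) and (\ref{dens}) give
\[
\|\cL m\|\lesssim\theta^{3/2},\qquad\|m_{\cdot+y}-m\|\lesssim\omega(|y|/\ell)^{1/2},
\]
and Taylor's formula gives $|\cL\psi|\lesssim|\cL m|+\theta^3/\theta_0$. By (\ref{const}) and (\ref{rho}),
\[
\langle W\psi w\rangle=\langle W\psi m^2\rangle+O(\varrho).
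\]

In the second term we move the spin at $x-e_1$ along its row to $x-(n+1)e_1$. From there we spread it over the translates by $x-ne_1$ of the rectangles $m^{1,1},\ldots,m^{\ell,\ell}$, doubling $p$ and $q$ alternately. Thus
\[
s_{x-e_1}=\tau_{x-ne_1}m^{\ell,\ell}+\sum_{i,y}G_i(y)\nabla_is_{x+y},\qquad|G_i|_2^2\lesssim\ln Z=\gamma^3 .
\]
None of the spins on the right enters $U_x$. The $U_x$ are orthogonal for fixed offsets, so $\|\sum_yG_i(y)U_{\cdot-y}\|\lesssim\gamma^{3/2}\|U\|$. By (\ref{ex}), the gradients contribute $O(\gamma^{3/2}\theta^2\|U\|)$. In the term with $m^{\ell,\ell}$, each spin multiplies an average of $\ell^2$ of the $U$'s, which depends only on columns to its right. That spin can be replaced by $B$, and the term is $O(\|B\|\,\theta\|U\|)$. Since $\|U\|\le\|W(b-\psi)\|$, the second term of (\ref{split}) is $O(\varrho)$.

For ${\cal F}_x$-measurable $F_x$ we have $\E F_x(a_x-b_x)=-\E F_x\nabla_1s_x$. By (\ref{ex}) and (\ref{bb}), we may thus replace $a$ by $b$, both in the third term of (\ref{split}) and in (\ref{f}), with an error $O(\gamma^{1/2}\theta^3)$.

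Collecting terms, we find
\[
\langle Wf\rangle=-\tfrac12\langle Wb^3\rangle+\tfrac13\langle Wb_+^3\rangle+\tfrac12\langle W\psi(b^2-m^2)\rangle+O(\varrho).
\]
The third term is $O(\varrho)$ by (\ref{bb}), (\ref{rho}), and $|b^2-m^2|\le2|m||b-m|+(b-m)^2$. The first two terms equal $-X/6+\frac23\langle Wb_-^3\rangle$. The sign of $X$ reflects the fact that an excess of density is convected toward the source. It allows us to absorb the error:
\[
\langle Wf\rangle\le-X/6+C\theta(\theta_0X)^{1/2}+C\theta_0\theta^2+C\delta'^3\le C'(\theta_0\theta^2+\delta'^3).
\]
With (\ref{Wf}) this proves (\ref{surf}).

\subsection{Scaling}

Take $z_0=Z$ and $\theta^4\asymp I(Z)/Z+Z^{-4}$. By Young's inequality, (\ref{surf}) becomes
\[
I(8Z)\le8^{-4}I(Z)+C(\ln Z)^2Z^{-3}+C{\cal E}(\delta')
\]
for large $Z\le L/13$. We iterate from a fixed scale, where (\ref{glob}) applies, and use the monotonicity of $I$. The result is
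\begin{equation}
I(Z)\lesssim\frac{(\ln Z)^2}{Z^3}+{\cal E}(\delta'),\qquad2\le Z\le L/2.\label{I}
\end{equation}

{\em Upper bounds.} The profile is largest for $\delta'=0$, so we assume this. By (\ref{I}) we can take $z_0=Z$ and $\theta\asymp\gamma^{3/2}/Z$. For large $z\le L/2$ put $Z=\lfloor z/7\rfloor$, so that column $z$ lies in $S_3$. According to (\ref{dens}), an average of $\Phi$ over columns of $S_3$ is $O(\gamma^{1/2}\theta)=O(\gamma^2/Z)$. According to (\ref{osc}), $\Phi$ varies over $S_3$ by $O(Z\theta^2/\gamma)=O(\gamma^2/Z)$. Thus $\Phi(z)\lesssim(\ln z)^{2/3}/z$. Together with $\Phi\le\delta$ from (\ref{dom}), this is the upper bound in (\ref{main}). For $Z=\lfloor L/13\rfloor$, Eq.~(\ref{dens}) gives $\Delta\lesssim\gamma^4/Z^2$, which is the upper bound in (\ref{mainj}).

{\em Lower bounds.} We first show that small dissipation forces a flat profile. Let $\varepsilon\le\varepsilon_0$ be small, and put $\gamma_\varepsilon=(\ln(1/\varepsilon))^{1/3}$. We claim that if $I(z)\lesssim\varepsilon^3$, then
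\begin{equation}
|\Phi(z')-\Phi(z)|\le\varepsilon/4\qquad\text{for }z\le z'\le L,\quad z'-z\le\kappa\gamma_\varepsilon^2/\varepsilon.\label{flat}
\end{equation}
Put $Z_*=\varepsilon^{-1}\gamma_\varepsilon^{-1/2}$, and set aside pieces of length $O(Z_*)$ at both ends of $[z,z']$. Since $|\E\nabla_1s|\le2h$, the Cauchy--Schwarz inequality bounds the variation of $\Phi$ on these pieces by $C(Z_*\varepsilon^3)^{1/2}=C\varepsilon\gamma_\varepsilon^{-1/4}$.

Cover the rest by intervals of dyadic lengths $Z\ge Z_*$, each at distance at least $6Z$ from both ends, using each length a bounded number of times. Each interval lies in the part $S_3$ of a strip contained in $[z,z']$. There we can take $\theta^4\asymp\varepsilon^3/Z+Z^{-4}$, and $\gamma\asymp\gamma_\varepsilon$. By (\ref{osc}), the variation of $\Phi$ over all these intervals is
\[
\lesssim\gamma_\varepsilon^{-1}\sum_Z\bigl[(Z\varepsilon^3)^{1/2}+Z^{-1}\bigr]\lesssim\varepsilon\,(\kappa^{1/2}+\gamma_\varepsilon^{-1/2}).
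\]
This proves (\ref{flat}) for small $\kappa$ and $\varepsilon_0$.

Now let $\delta'=\varepsilon$, let $\delta\in[0,1]$ be arbitrary, and assume that
\begin{equation}
C_1(\ln L)^{2/3}/L\le\varepsilon\le\varepsilon_0\label{range}
\end{equation}
with a large constant $C_1$. Put $z_0=\lfloor L/2\rfloor$ and $Z=\lfloor L/24\rfloor$. Equation (\ref{I}) gives $I(z_0)\lesssim\varepsilon^3+\varepsilon\Delta$, and then (\ref{dens}) gives
\[
\Delta^2\lesssim(\ln L)^{2/3}L^{-1}(\varepsilon^3+\varepsilon\Delta)\le C_1^{-1}(\varepsilon^4+\varepsilon^2\Delta).
\]
Hence $\Delta\le\varepsilon^2$ and $I(z_0)\lesssim\varepsilon^3$. By (\ref{cur}), $\Phi(L)\le-3\varepsilon/4$. By (\ref{flat}), $\Phi\le-\varepsilon/2$ within distance $\min\{L/2,\kappa\gamma_\varepsilon^2/\varepsilon\}$ of the last column.

After reflection, and by monotonicity in $\delta$, this reads
\[
\Phi(z)\ge\varepsilon/2\qquad\text{for }\delta\ge\varepsilon,\quad0\le\delta'\le1,\quad z\le\min\{L/2,\kappa\gamma_\varepsilon^2/\varepsilon\}.
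\]
Given $\delta$ and $z$, choose $\varepsilon=\min\{\delta,\varepsilon_0,c_1(\ln z)^{2/3}/z\}$, with $c_1$ so small that $z\le\kappa\gamma_\varepsilon^2/\varepsilon$. Condition (\ref{range}) holds if $L\ge L_0(\delta)$ and $z\le cL$. The lower bound in (\ref{main}) follows.

For the current, take $\delta'=0$ and $\delta=\varepsilon=c_2(\ln L)^{2/3}/L$, with $c_2$ so small that $L\le\kappa\gamma_\varepsilon^2/\varepsilon$. Suppose that $\Delta\le\varepsilon^2$. Then (\ref{glob}) gives $I(1)\lesssim\varepsilon^3$, while (\ref{cur}) gives $\Phi(1)\ge3\varepsilon/4$ and $\Phi(L)\le\varepsilon^2$. This contradicts (\ref{flat}). Therefore $\Delta>\varepsilon^2$. Since $\Delta$ increases with $\delta$ and $\delta'$, the lower bound in (\ref{mainj}) follows.

\section{Summary and outlook}\label{sum}

We have proved that the density profile of the planar exclusion process in the maximal current phase decays like $(\ln z)^{2/3}/z$. The bounds hold at every distance from the source and uniformly in its strength. They show that a weak source creates a plateau of width $\delta^{-1}|\ln\delta|^{2/3}$, and that beyond the plateau the order of the profile no longer depends on the source. For a sink at the bulk density we have also determined the order $(\ln L)^{4/3}/L^2$ of the excess current, and we have bounded the dissipation beyond distance $z$ by $C(\ln z)^2/z^3$.

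Some questions remain open.

1) We have not shown that $z(\ln z)^{-2/3}\Phi(z)$ converges. One expects a limit that is fixed by the amplitude of the bulk diffusivity~\cite{Moulard}. Our induction loses a constant factor, and some errors in the surface term are of the same order as the bound (\ref{surf}).

2) The upper bound on the current is proved only for $\delta'=0$. Two strong reservoirs would require a balance with two cuts and a replacement for (\ref{neg}).

3) The proof uses monotonicity and the invariance of product measures in the bulk. Lattice gases at finite temperature generally have neither property, and there the long-range correlations discussed in Ref.~\cite{JO} would have to be controlled.

\appendix

\section{Induction over length scales}\label{A}

Here we prove (R1) and (R2). Costs are subadditive. We need three further operations on representations. Each of them raises the size at most to a fixed power of the sizes of its ingredients.

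(i) A neutral polynomial may be translated at no cost, since $(\tau_y-1)V$ has the form of the last term of (\ref{rep}). Let $V$ be neutral of size $R$, and let $\Theta$ depend only on sites outside the box of radius $R$. By (\ref{neut}), $V\Theta$ costs at most $R^C|\Theta|_2$.

(ii) Let $V$ have a representation of size $R$ and cost $\Gamma$, and let $\Theta$ depend only on sites outside the box of radius $R+2$. Multiply (\ref{rep}) by $\Theta$ and use
\[
\Theta\cL u=\cL(\Theta u)-u\cL\Theta,\qquad
\Theta(\tau-1)v=(\tau-1)(v\,\tau^{-1}\Theta)+v\,(\tau^{-1}-1)\Theta .
\]
The products $\Theta u$ and $v\,\tau^{-1}\Theta$ are neutral, and $|\Theta P_i|_2=|\Theta|_2|P_i|_2$. By (i), $\Theta V$ costs at most
\begin{equation}
\Gamma|\Theta|_2+R^C\Bigl(|\cL\Theta|_2+\sum_i|(\tau_{e_i}-1)\Theta|_2\Bigr).\label{mult}
\end{equation}

(iii) If $F$ is homogeneous of degree three, then $(\tau_{e_i}-1)F$ costs at most $1$. To see this, let $m',m''$ be means over two well separated squares of side $k$, away from the origin. The difference between $F$ and a suitable multiple of $s_0m'm''$ is neutral. Moreover, $(\tau_{e_i}-1)(s_0m'm'')$ costs $O(1/k)$, as one sees by translating one factor at a time. It suffices to take $k$ a large multiple of $1+|F|_1$.

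If $\ln R\le M^3$, the trivial representation with $P_1=1$ proves (R1). Let $\ln R>M^3$, and assume (R1) for all sizes up to $R^{1/2}$. In this appendix $\gamma=(\ln R)^{1/3}$, and $r=R^{1/C_0}$ with an absolute constant $C_0$. The constants in $\lesssim$ do not depend on $M$, which is taken large.

{\em A quadratic test function.} Let $\Lambda(u)=\min\{1,(2-|u|)_+\}$ and
\[
K_k(y)=\Lambda\bigl(y_1/(100\gamma2^k)\bigr)\,\Lambda\bigl(y_2/2^k\bigr).
\]
Let $K$ be the sum of the $K_k$ with $r\le2^k\le r^2$, minus a multiple of the next one. We choose this multiple so that $\sum_{y\ne0}K(y)=0$; it lies between $0$ and $1$. The kernel $K$ is even and is constant for $|y|_\infty\le r$, with $K(0)\asymp\gamma^3$. Put
\[
\Theta=\sum_yK(y)s_y,\qquad\Theta_i=\Theta-\tau_{-e_i}\Theta,\qquad u=s_0\Theta-K(0).
\]
Then $u$ is neutral. Each $K_k$ contributes $O(1/\gamma)$ to $|\Theta_1|_2^2$ and $O(\gamma)$ to $|\Theta_2|_2^2$, with bounded overlap. If $k_1(y)=K(y)-K(y+e_1)$ denotes the kernel of $\Theta_1$, we obtain
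\begin{equation}
|\Theta_1|_2\lesssim\gamma,\qquad|\Theta_2|_2\lesssim\gamma^2,\qquad|\nabla k_1|_2\lesssim r^{-1/2}.\label{Th}
\end{equation}
The kernel $k_1$ is supported in the cone $|y_1|\ge30\gamma|y_2|$, outside the box of radius $r$.

The equation of motion is
\[
\cL s_0=\sum_i(1-\tau_{e_i})J_i,\qquad J_1=-\tfrac12(\nabla_1s+w),\qquad J_2=-\tfrac12\nabla_2s .
\]
Exchanges at the origin leave $\Theta$ unchanged, so $\cL u=\Theta\cL s_0+s_0\cL\Theta$. Summation by parts and the evenness of $K$ give
\begin{align*}
\Theta\cL s_0&=\sum_i\bigl[J_i\Theta_i+(1-\tau_{e_i})(J_i\,\tau_{-e_i}\Theta)\bigr],\\
s_0\cL\Theta&=\sum_i\Bigl[J_i\Theta_i+\sum_y\bigl(K(y)-K(y-e_i)\bigr)(\tau_y-1)(s_{-y}J_i)\Bigr].
\end{align*}
The polynomials $s_{-y}J_i$ that occur here, and $J_2\tau_{-e_2}\Theta$, are sums of neutral and cubic terms. So is $J_1\tau_{-e_1}\Theta+K(0)s_{-e_1}$, because
\[
(s_0+s_{-e_1})\nabla_1s=0,\qquad(s_0+s_{-e_1})w=s_0+s_{-e_1}.
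\]
By (i) and (iii) we conclude that, up to terms of cost $O(1)$,
\begin{equation}
K(0)\nabla_1s=\cL u+\Theta_1\nabla_1s+\Theta_2\nabla_2s+\Theta_1w .\label{key}
\end{equation}
The first three terms on the right cost $O(\gamma^2)$. It remains to treat $\Theta_1w$.

{\em Coarse graining of the current.} We move the spin $s_{-e_1}$ of $w$ to $m^{1,1}=s_{-e_1-e_2}$, at cost $|\Theta_1|_2$. We then spread it by successive doublings until $q$ reaches a power of two $q_*\asymp r^C$. Group the doublings into stages, where stage $k$ has $2^k\le\log_2(2q)<2^{k+1}$. Let $q_k$ be the smallest $q$ in stage $k$. In this stage we use the aspect ratio
\[
\sigma_k=\max\{1,2^{k/3}/M\}\le\gamma .
\]
More precisely, we pass through the rectangles with $\sigma_kq\le p<2\sigma_kq$, always doubling $p$ before $q$. By (\ref{flow}), the longitudinal and transverse kernels of stage $k$ satisfy
\[
|G_1|_2^2\lesssim2^k\sigma_k,\qquad|G_2|_2^2\lesssim2^k/\sigma_k,\qquad|\nabla G_1|_2^2\lesssim\sigma_k/q_k .
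\]
They are supported in the cone $|y_1|\le10\gamma|y_2|$, with $|y_2|\ge q_k$. Such a point $y$ is at distance at least $|y_2|/2$ from the support of $k_1$. Hence no two spins in the following products coincide.

After translation by (i), stage $k$ contributes $H_1\nabla_1s+H_2\nabla_2s$, where
\[
H_i=\sum_yG_i(y)\,\tau_{-y}(s_0\Theta_1),\qquad|H_i|_2\lesssim|G_i|_2|\Theta_1|_2 .
\]
The transverse term costs $O((2^k/\sigma_k)^{1/2}\gamma)$. If $\sigma_k=1$, so does the longitudinal term.

If $\sigma_k>1$, we apply (\ref{mult}) to $H_1\nabla_1s$. For $\nabla_1s$ we use the representation of size $R_k=\min(q_k,r)^\kappa$ given by the induction hypothesis. Since $\ln R_k\gtrsim2^k$, its cost is $\lesssim M2^{-k/3}=1/\sigma_k$. The polynomial $H_1$ depends only on sites at distance at least $q_k/2$ from the origin. It is quadratic, with kernel $G_1(-x)k_1(x'-x)$, and its two spins are never neighbors. After summation by parts, each monomial of $\cL H_1$ arises from a bounded number of terms. Therefore
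\[
|\cL H_1|_2+\sum_i|(\tau_{e_i}-1)H_1|_2\lesssim|\nabla G_1|_2|k_1|_2+|G_1|_2|\nabla k_1|_2 .
\]
For small $\kappa$, the error term in (\ref{mult}) is thus $O(\gamma q_k^{-1/4}+r^{-1/4})$. Its sum over $k$ is $O(\gamma)$. The main term in (\ref{mult}) is again $O((2^k/\sigma_k)^{1/2}\gamma)$.

For every $k$ we have $2^k/\sigma_k\le M2^{2k/3}$, and $2^k\lesssim\gamma^3$. The sum over the stages is geometric, and the total cost is $O(M^{1/2}\gamma^2)$.

We are left with $\Theta_1s_0m^{p,q_*}$. The factor $\Theta_1s_0$ is neutral and has size at most $r^{C}$. By (i), this term costs at most $r^C/q_*$, which is less than $1$ if $q_*$ is a sufficiently high power of $r$.

All polynomials used have size bounded by a fixed power of $r$. We choose $C_0$ so that this power is at most $R$. Dividing (\ref{key}) by $K(0)\asymp\gamma^3$, we obtain a representation of $\nabla_1s$ of size $R$ and cost at most $CM^{1/2}/\gamma$. This is at most $M/\gamma$ once $M\ge C^2$. The induction is complete.

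To prove (R2), repeat the coarse graining with $\Theta_1$ replaced by $1$ and with $R_k=q_k^\kappa$, stopping at the given $q$. Now $H_i=\sum_yG_i(y)s_{-y}$. Stage $k$ costs $O(M^{1/2}2^{k/3})$, and the sum over the stages is $O((\ln q)^{1/3})$.

\section{Coarse graining in the steady state}\label{B}

Here we prove (\ref{const}). Put
\[
Q=\|\Omega m\|+\theta\|\Omega\|_\infty .
\]
An error is admissible if it is $O(\gamma\omega\theta^2+\theta Q)$. By (\ref{Bm}), $\|\Omega B_{\cdot+y}\|\lesssim Q$ for $|y|_\infty\le4\ell$.

Let $q_0\asymp\ell^\kappa$ be a power of two, and let $p_0\asymp\gamma q_0$ be given by (R2). By (\ref{hyp}), $[\Omega]\lesssim\gamma\omega\theta^{1/4}$. For small $\kappa$, (R2) and (\ref{tr}) allow us to replace $w$ by $s_0m^{p_0,q_0}$ with an admissible error.

We continue the doublings with $p/q\asymp\gamma$ until $p=\ell$, and then double $q$ until $q=\ell$. By (\ref{flow}), the total kernels are supported in $-2\ell<y_1\le-p_0$, $|y_2|<2\ell$, and satisfy
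\begin{gather*}
|G_1|_2\lesssim\gamma^2,\qquad|G_2|_2\lesssim\gamma,\qquad|G_i|_1\lesssim\ell,\qquad\sum_yG_1(y)^2|y|\lesssim\gamma\ell,\\
|\nabla G_1|_2\lesssim q_0^{-1/3},\qquad|\nabla G_1|_1\lesssim\gamma^4 .
\end{gather*}
The error made in replacing $m^{p_0,q_0}$ by $m^{\ell,\ell}$ is
\[
\sum_i\langle H^i\,\nabla_is\rangle,\qquad H^i_x=\sum_yG_i(y)\,\Omega_{x-y}s_{x-y}.
\]
By (\ref{mart}), $\|H^2\|\lesssim\gamma\omega+\ell Q$. By (\ref{ex}), the transverse term is admissible.

For the longitudinal term put $Y_x=\sum_yG_1(y)s_{x-y}$. Equations (\ref{mart}) and (\ref{hyp}) give
\[
\|H^1-\Omega Y\|\lesssim\gamma^{1/2}\omega+\ell Q,\qquad\|\Omega Y\|\lesssim\gamma^2\omega+\ell Q .
\]
By (\ref{ex}) we may replace $H^1$ by $\Omega Y$.

Next we truncate. Let $T=\theta^{-1/8}$ and $\tilde Y=T\chi(Y/T)$. As in (\ref{mart}), write $Y=Y'+Y''$, where $Y'$ is the martingale part. Azuma's inequality gives $\|Y'^2\|\lesssim|G_1|_2^2\lesssim\gamma^4$, and we have $\|\Omega Y''\|\lesssim\ell Q$. Since $|Y-\tilde Y|\le Y'^2/T+|Y''|$,
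\[
\|\Omega(Y-\tilde Y)\|\lesssim\omega+\ell Q .
\]
By (\ref{ex}) we may also replace $Y$ by $\tilde Y$.

The field $\Omega\tilde Y$ varies slowly. Summation by parts, (\ref{mart}), and (\ref{Bm}) give
\[
\|\cL Y\|+\|Y_{\cdot+e_i}-Y\|\lesssim|\nabla G_1|_2+|\nabla G_1|_1\theta^{1/2}\lesssim q_0^{-1/3}.
\]
By Taylor's formula, $|\cL\tilde Y|\lesssim|\cL Y|+|\nabla G_1|_2^2/T$. No bond joins the supports of $\Omega_x$ and $\tilde Y_x$, so the Leibniz rule applies, and
\[
[\Omega\tilde Y]\lesssim\gamma\omega\,(q_0^{-1/3}+\theta^{1/8})+T\omega\theta^{1/2}.
\]
We now use (\ref{tr}) and (R1), with $R$ a sufficiently small power of $q_0$. The result,
\[
|\langle\Omega\tilde Y\,\nabla_1s\rangle|\lesssim\theta^2\bigl(\gamma^{-1}(\gamma^2\omega+\ell Q)+\omega\bigr),
\]
is admissible.

It remains to consider $\langle\Omega\,s\,m'\rangle$, where $m'_x=\tau_xm^{\ell,\ell}$. Let $m''_x$ be the mean over a third square of side $\ell$, disjoint from the other two. By (\ref{ex}), replacing $s_x$ by $m''_x$ causes an error $O(\theta\|\Omega m'\|)$, which is $O(\theta Q)$ by (\ref{two}). Again by (\ref{two}),
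\[
\langle\Omega\,m'm''\rangle=\langle\Omega\,m^2\rangle+O(\theta Q).
\]
Since $\theta Q\lesssim\theta\|\Omega m\|+\gamma\omega\theta^2$, this proves (\ref{const}).

\end{document}
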